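# Equivariant K-stability of polarised varieties: true for semistability, false for polystability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Codogni and Stoppa conjectured that K-polystability can be tested on test configurations that are equivariant under a reductive group of automorphisms. For tori, they replaced a test configuration by an equivariant filtration that need not be finitely generated. We replace it by genuine equivariant test configurations, with arbitrarily small loss, for every normal polarised variety and every group. Hence K-semistability can always be tested equivariantly. We also show that the loss cannot be removed and that the conjecture is false, already for a smooth fourfold and the group $\mathbb C^*$ or $\mathbb Z/3$. The same construction gives a K-stable smooth fourfold with discrete automorphism group and no constant scalar curvature Kähler (cscK) metric.

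## 1. Introduction

### Conventions

We work over $\mathbb C$ and follow [BHJ1]. A polarised variety $(X,L)$ is a normal projective variety of dimension $n$ with an ample $\mathbb Q$-line bundle. Test configurations $(\mathcal X,\mathcal L)$ are normal and relatively ample, of any exponent. K-polystability and its equivariant version are tested on these, as in [CS].

Put $R_k=H^0(X,kL)$ and $h(k)=\dim R_k$, for divisible $k$. A test configuration defines a filtration
$$\chi(s)=\max\{\lambda\in\mathbb Z: t^{-\lambda}s\in H^0(\mathcal X,k\mathcal L)\},\qquad 0\ne s\in R_k,$$
with $\chi(ss')\ge\chi(s)+\chi(s')$ and $|\chi|=O(k)$. Its *weights* are its values on an adapted basis. Any two filtrations of a finite-dimensional space have a common adapted basis. The sum $w(k)$ of the weights satisfies
$$\frac{w(k)}{k\,h(k)}=E-\frac{\mathrm{DF}}{2k}+O(k^{-2}).\tag{1.1}$$

The weights divided by $k$ equidistribute to the Duistermaat–Heckman measure $\mathrm{DH}$. Its mean is $E=\mathcal L^{n+1}/((n+1)L^n)$, computed on the compactification over $\mathbb P^1$. Its standard deviation is the norm $\|\mathcal X\|_2$, and $J=\max\operatorname{supp}\mathrm{DH}-E$. The non-Archimedean Mabuchi functional is
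$$M(\mathcal X)=\frac{(K_{\mathcal X/\mathbb P^1}+\mathcal X_{0,\rm red}-\mathcal X_0)\cdot\mathcal L^n}{L^n}-\frac{nK_X\cdot L^{n-1}}{L^n}\,E.\tag{1.2}$$
One has $M\le \mathrm{DF}$. A normalised base change of degree $d$ multiplies $M$ and $\|\cdot\|_2$ by $d$, and gives $M=\mathrm{DF}$ when $d$ is divisible enough.

### Previous results

Conjecture 1 of [CS] states that, for reductive $G\subset\operatorname{Aut}(X,L)$, $G$-equivariant K-polystability is equivalent to K-polystability. The best results I know are the following.

* For a torus $T$, Codogni and Stoppa [CS, Theorem 2] attach to a test configuration a $T$-invariant filtration whose asymptotic Chow weight is at most $\mathrm{DF}$. *If* it is finitely generated, it gives an equivariant test configuration with the same $\mathrm{DF}$ and norm.
* For anticanonically polarised Fano varieties the conjecture holds, by Datar–Székelyhidi [DS], Li–Wang–Xu [LWX] and, in general, Zhuang [Zh].
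* For smooth $X$, equivariant criteria for the stronger notions of $\widehat K$-polystability and uniform K-polystability were obtained through cscK metrics by Boucksom–Jonsson [BJ] and Trusiani [Tr].
* For smooth $X$ and connected reductive $G$, equivariant K-semistability implies K-semistability [GKM, Theorem 5.1].
* J. Liu [Liu] constructed a K-polystable fivefold with $\operatorname{Aut}^0=\mathbb C^*$ and no cscK metric. He verified the Codogni–Stoppa conjecture for it, and asked whether the Yau–Tian–Donaldson conjecture holds when $\operatorname{Aut}^0(X)$ is trivial.

### New results

**Theorem A.** *Let $(X,L)$ be a normal polarised variety, $G\subset \operatorname{Aut}(X,L)$ any algebraic subgroup, and $\mathcal X$ a test configuration. There are $G$-equivariant test configurations $\mathcal X_i$ with*
$$\limsup M(\mathcal X_i)\le M(\mathcal X)\le\mathrm{DF}(\mathcal X),\qquad \limsup\|\mathcal X_i\|_2\le\|\mathcal X\|_2 .$$
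*If $G$ is a torus, one can also arrange $\mathrm{DH}(\mathcal X_i)\to \mathrm{DH}(\mathcal X)$ and $\|\mathcal X_i\|_2\to\|\mathcal X\|_2$.*

*In particular, $(X,L)$ is K-semistable if and only if it is $G$-equivariantly K-semistable.*

There is no finite generation hypothesis. The variety need not be $\mathbb Q$-Gorenstein, and $G$ need not be connected or reductive.

**Theorem B.** *There is a smooth polarised fourfold $(X,L)$ with $\operatorname{Aut}^0(X)=T\cong\mathbb C^*$ such that:*

1. *$(X,L)$ is K-semistable, and is $G$-equivariantly K-polystable for $G=T$ and for $G=\mu_3\subset T$;*
2. *$(X,L)$ has a non-product test configuration $\mathcal X$ with smooth central fibre and $\mathrm{DF}(\mathcal X)=0$;*
3. *no $T$-equivariant test configuration has $M\le 0$ and the same measure $\mathrm{DH}$ as $\mathcal X$.*

*Thus Conjecture 1 of [CS] is false, and the sequence in Theorem A cannot in general be taken constant.*

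**Theorem C.** *There is a smooth polarised fourfold with trivial $\operatorname{Aut}^0(X)$ that is K-stable, is not uniformly K-stable, and has no cscK metric.*

Theorem C answers Liu's question negatively. His example, following [ACGT], rests on an irrational root of a polynomial. Ours rests on a line bundle that is nef and big but not semiample, as in Zariski's classical example.

Sections 2–4 prove Theorems B and C. Section 5 is independent of them and proves Theorem A. Only Section 5 depends on a recent preprint, namely [Tr].

## 2. A family of fourfolds

Fix an elliptic curve $C$, a line bundle $A$ of degree $2$ on $C$, and a **non-torsion** line bundle $N$ of degree $0$. Let $B=\mathbb P^1$, with hyperplane class $H$. We write line bundles additively and omit pullbacks.

A pair $e=(e_1,e_2)$ of elements of $H^1(C,-A)\otimes H^0(B,4H)$ defines an extension on $C\times B$,
$$0\to\mathcal O(4H)\to\mathcal E_e\to A^{\oplus2}\to0 .$$
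Put
$$X_e=\operatorname{Proj}\operatorname{Sym}\mathcal E_e,\qquad L_e=\mathcal O(1)+\tfrac15H+N.$$
Call $e$ **free** if $(e_1(b),e_2(b))\neq0$ for every $b\in B$.

**Lemma 2.1.** *$L_e$ is nef. It is ample if $e$ is free, and is not semiample otherwise.*

*Proof.* The bundle $\mathcal E_e$ is an extension of nef bundles, so it is nef. If $e(b)=0$, then $\mathcal E_e|_{C\times b}$ has the quotient $\mathcal O_C$. This gives a copy of $C$ in $X_e$ on which $5L_e$ restricts to $5N$, which is not semiample.

Suppose $e$ is free. We use an argument of Gieseker. Let $W$ be a nonzero quotient bundle of $\mathcal E_e|_{C\times b}$ of degree $\le0$. The cokernel of $\mathcal O_C\to W$ is a quotient of $A^{\oplus2}$ of degree $\le0$, hence zero. So $W=\mathcal O_C$ and the extension splits on $C\times b$, a contradiction. By Hartshorne's criterion [Ha], $\mathcal E_e|_{C\times b}$ is ample. Thus $\mathcal O(1)$ is nef and relatively ample over $B$, so $\mathcal O(1)+\frac15H$ is ample. ∎

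### Coordinates

The subbundle $\mathcal O(4H)$ gives a section $\sigma$ of $\mathcal O(1)-4H$. Its divisor is $D=C\times B\times\Pi$, where $\Pi=\mathbb P^1$.

A **frame** is a choice of homogeneous coordinates $(y,z)$ on $B$ and $(f_1,f_2)$ on $\Pi$. A linear change of $(f_1,f_2)$ changes $(e_1,e_2)$ in the same way. A frame determines the curve $Z=\{f_2=z=0\}\subset D$.

Cover $C$ by two affine open sets $C',C''$, and lift $H^1(C,-A)$ linearly to Čech cocycles. Then each $e_i$ is a quartic form in $y,z$ with coefficients in $\Gamma(C'\cap C'',-A)$. Over $C'$ and $C''$ the $f_i$ lift to sections $f_i'$ and $f_i''$ of $\mathcal O(1)-A$, and $X_e$ is described by the gluing
$$f_i''=f_i'+e_i(y,z)\,\sigma.\tag{2.1}$$

### Sections

Let $k>0$ be divisible by $5$. For $0\le j\le k$ put $m=m(k,j)=21k/5-4j$ and
$$R_{k,j}=H^0\big(D,kL_e-(k-j)D\big)=H^0(C,jA+kN)\otimes H^0(\Pi,\mathcal O(j))\otimes H^0(B,mH).$$
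These line bundles on $D$ have no higher cohomology. This includes $j=0$, because $kN$ is nontrivial, and in that case $R_{k,0}=0$. Filtering $\operatorname{Sym}^k\mathcal E_e$ by powers of $\sigma$ therefore shows that the graded space of $R_k$ for $\operatorname{ord}_D$ is $\bigoplus_{j=1}^kR_{k,j}$. We have
$$h_{k,j}:=\dim R_{k,j}=2j(j+1)(m+1).$$

Fix a frame, and let $0\neq s\in R_k$ have $\operatorname{ord}_Ds=\nu_0=k-j$. Expand its leading term in $R_{k,j}$ in the monomials $f_1^{j-\nu_1}f_2^{\nu_1}y^{m-\nu_2}z^{\nu_2}$, and take the lexicographically least $(\nu_1,\nu_2)$ that occurs. Put $\nu(s)=(\nu_0,\nu_1,\nu_2)$, and let $\operatorname{in}(s)$ be the corresponding coefficient.

Then $\nu$ is a valuation, $\operatorname{in}$ is multiplicative, and the associated graded ring is the domain
$$S=\bigoplus_k\bigoplus_{u\in kP\cap\mathbb Z^3}S_{k,u},\qquad S_{k,u}=H^0(C,(k-u_0)A+kN),$$
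where
$$P=\{0\le u_0\le1,\quad 0\le u_1\le 1-u_0,\quad 0\le u_2\le \tfrac15+4u_0\}.$$

The numbers $4$ and $\frac15$ were chosen for the next lemma. Put
$$p(x)=x^2(21-20x),\qquad \Omega(x)=\tfrac12x^3(1-x)(7-6x).$$
Both are positive on $(0,1)$. The polynomial $\Omega$ plays the role of the extremal polynomial of [ACGT].

**Lemma 2.2.** *For $g$ continuous and concave on $[0,1]$,*
$$\sum_j\frac{h_{k,j}}{h(k)}\,g(j/k)=\frac12\int_0^1pg-\frac1{2k}\int_{(0,1)}\Omega\cdot(-g'')+o(1/k).$$

*Proof.* With $x=j/k$ and $q(x)=21x-15x^2$, we have $h_{k,j}=\frac25\big(k^3p(x)+k^2q(x)+O(k)\big)$. The trapezoid rule has error $o(1/k)$ for absolutely continuous functions. Since $p(0)=0$ and $p(1)=1$,
$$\sum_jh_{k,j}\,g(j/k)=\tfrac25k^4\Big(\int pg+\frac1k\Big(\int qg+\tfrac12g(1)\Big)+o(1/k)\Big).$$
For $g=1$ this gives $h(k)=\frac25k^4(2+6/k+o(1/k))$. So the coefficient of $1/(2k)$ in the quotient is $\int(q-3p)g+\frac12g(1)$.

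Now $\Omega''=21x-78x^2+60x^3=q-3p$. Also $\Omega(0)=\Omega'(0)=\Omega(1)=0$ and $\Omega'(1)=-\frac12$. Integrating by parts twice shows that the coefficient equals $\int\Omega g''$. ∎

### Standard degenerations

Given a frame and $\xi=(\xi_0,\xi_1,\xi_2)\in\mathbb Z_{\ge0}^3$, put
$$e(t)=\big(t^{\xi_0}e_1(y,t^{\xi_2}z),\ \ t^{\xi_0-\xi_1}e_2(y,t^{\xi_2}z)\big).$$
Call $\xi$ **admissible** if $e(t)$ is polynomial in $t$. In that case the pairs $(X_{e(t)},L_{e(t)})$ form a smooth projective family $(\mathcal X_\xi,\mathcal L_\xi)$ over $\mathbb A^1$.

By (2.1), the substitution $(\sigma,f_2,z)\mapsto(t^{\xi_0}\sigma,t^{\xi_1}f_2,t^{\xi_2}z)$ in both charts trivialises this family over $t\ne0$. The resulting $\mathbb C^*$-action extends over $t=0$.

Put $K=\mathbb C(C)$ and trivialise $A$ at the generic point of $C$. Then
$$\mathbb C(X_e)=K(z_0,z_1,z_2),\qquad z_0=\sigma y^4/f_1',\quad z_1=f_2'/f_1',\quad z_2=z/y.$$
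The central fibre of $\mathcal X_\xi$ induces the monomial valuation $v_\xi$ that is trivial on $K$ and has $v_\xi(z_i)=\xi_i$.

If $e$ and $e(0)$ are free, then $\mathcal X_\xi$ is a test configuration by Lemma 2.1. Its weights are the numbers $\xi\cdot u$, with multiplicity $\dim S_{k,u}$. Their mean for fixed $j$ is $kg(j/k)$ with $g$ affine. Hence $\mathrm{DF}(\mathcal X_\xi)=0$ by Lemma 2.2.

**Theorem 2.3.** *Let $e$ be free. Every test configuration $\mathcal X$ of $(X_e,L_e)$ has $\mathrm{DF}\ge0$. If $\mathrm{DF}=0$, then up to a shift of linearisation $\mathcal X\cong\mathcal X_\xi$, for some frame and some admissible $\xi$ with $e(0)$ free.*

*More precisely, such an $\mathcal X$ determines a subvariety $C\times B'\times\Pi'\subset D$, where each of $B'$, $\Pi'$ is a point or the whole line. It is preserved by every automorphism that preserves $D$ and $\chi$. Any frame whose curve $Z$ lies in it can be used.*

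## 3. Proof of Theorem 2.3

Write $X=X_e$. Degrees $k$ run over the multiples of a fixed, sufficiently divisible $r$. Fix any frame.

Step 1 combines the concave transforms of [WN, BC] with the trapezoid estimate in Mumford's proof of the Chow stability of curves [Mu]. Liu [Liu] also studies the equality case through specialised filtrations and their transforms.

### Step 1. The inequality

The filtration $\chi$ induces a multiplicative filtration on $S$:
$$\bar\chi(a)=\max\{\chi(s):\nu(s)=u,\ \operatorname{in}(s)=a\},\qquad 0\neq a\in S_{k,u}.$$
It has the same weights as $\chi$ in each degree $k$. Let $\lambda_1(k,u)\ge\dots\ge\lambda_{2j}(k,u)$ be its weights on $S_{k,u}$, where $j=k-u_0$.

Consider the semigroup
$$\Gamma=\{(k,u,i):u\in kP\cap\mathbb Z^3,\ 0\le i<2(k-u_0)\},$$
and put $c(k,u,i)=\lambda_{i+1}(k,u)$. Nonzero spaces of sections on a curve satisfy $\dim VW\ge\dim V+\dim W-1$, as one sees from vanishing orders at a point. So $c$ is superadditive.

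Consequently the closure of $\{(\alpha/k,\tau):(k,\alpha)\in\Gamma,\ \tau\le c(k,\alpha)/k\}$ is convex. It is the hypograph of a bounded, upper semicontinuous, concave function $\Theta$ on
$$\Delta=\{(u,\eta):u\in P,\ 0\le\eta\le2(1-u_0)\}.$$
Since $\Delta$ is a polytope, $\Theta$ is continuous.

*If $\alpha_k/k\to\alpha\in\Delta^\circ$, then $c(k,\alpha_k)/k\to\Theta(\alpha)$.* The upper bound is clear. For the lower bound, fix $\varepsilon>0$. Choose $(k_0,\beta)\in\Gamma$ with $c(k_0,\beta)/k_0>\Theta(\alpha)-\varepsilon$, and with $\beta/k_0$ so near $\alpha$ that $\alpha-(1-\varepsilon)\beta/k_0\in\varepsilon\Delta^\circ$. For large $k$,
$$(k,\alpha_k)-\lfloor(1-\varepsilon)k/k_0\rfloor(k_0,\beta)\in\Gamma.$$
Superadditivity gives $\liminf c(k,\alpha_k)/k\ge\Theta(\alpha)-O(\varepsilon)$, as required.

It follows that $\Theta$ is non-increasing in $\eta$, and that $E$ is the mean of $\Theta$ over $\Delta$.

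We have $\lambda_1(k,u)\le k\Theta(u/k,0)$. Because $C$ is elliptic, we also have
$$\lambda_i(k,u)\le k\,\Theta(u/k,i/k)\qquad(2\le i\le 2j).\tag{3.1}$$
To see this, take $V\subset S_{k,u}$ of dimension $i$ on which $\bar\chi\ge\lambda_i$. It generates an invertible subsheaf $\mathcal V$ with $\deg\mathcal V=h^0(\mathcal V)\ge i$. The section ring of $\mathcal V$ is finite over $\operatorname{Sym}V$, so $H^0(\mathcal V^l)=V^{l-l_0}H^0(\mathcal V^{l_0})$ for some $l_0$ and all $l\ge l_0$. Hence $c(lk,lu,li-1)\ge l\lambda_i-O(1)$. Letting $l\to\infty$ gives (3.1).

On $[0,1]^4$ put
$$\Phi(x,\theta)=\Theta\big(1-x,\ \theta_1x,\ \theta_2(\tfrac{21}5-4x),\ 2\theta_3x\big),\qquad g(x)=\int\Phi(x,\theta)\,d\theta .$$
The function $\Phi$ is continuous and concave in each variable separately. So $g$ is continuous and concave.

For a concave function $\phi$ on $[0,1]$, inscribed trapezoids give
$$I_l\phi:=\frac1{l+1}\sum_{i=0}^l\phi(i/l)\le\int\phi-\frac1{l+1}\Big(\int\phi-\frac{\phi(0)+\phi(1)}2\Big)\qquad(l\ge1),$$
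$$I'_l\phi:=\frac1l\Big(\phi(0)+\sum_{i=2}^l\phi(i/l)\Big)\le\int\phi-\frac{\phi(2/l)-\phi(1)}{2l}\qquad(l\ge2).$$

By (3.1), the mean of the numbers $\lambda_i(k,u)/k$ with $u_0=k-j$ is at most $(I_j\otimes I_m\otimes I'_{2j})\Phi(j/k,\cdot)$. Apply the two inequalities one variable at a time. This bounds the mean by $g(j/k)-\rho_{k,j}/k$, where $\rho_{k,j}\ge0$. As $k\to\infty$ and $j/k\to x\in(0,1)$,
$$\rho_{k,j}\to\rho(x)=\frac{\delta_1(x)}x+\frac{\delta_2(x)}{21/5-4x}+\frac{\delta_3(x)}{4x},$$
where the nonnegative functions $\delta_i$ are
$$\delta_i=\int\Big(\Phi-\frac{\Phi|_{\theta_i=0}+\Phi|_{\theta_i=1}}2\Big)d\theta\quad(i=1,2),\qquad\delta_3=\int\big(\Phi|_{\theta_3=0}-\Phi|_{\theta_3=1}\big)d\theta.$$

A change of variables gives $E=\frac12\int pg$. Now (1.1), Lemma 2.2 and Fatou's lemma give
$$\mathrm{DF}(\mathcal X)\ \ge\ \int\Omega\cdot(-g'')+\int p\rho\ \ge\ 0 .$$

**From now on assume $\mathrm{DF}=0$.** Then $g$ is affine and all the $\delta_i$ vanish. So $\Phi$ is independent of $\theta_3$ and affine in each of $x,\theta_1,\theta_2$.

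Thus $\Theta$ is a smooth concave function of $u\in P^\circ$, and it is affine along three independent lines through each point. Its Hessian therefore vanishes. Write
$$k\Theta(u/k)=\ell(k,u)=\ell_0k+\xi\cdot u,\qquad \ell_0\in\mathbb R,\ \xi\in\mathbb R^3.$$
Then $c\le\ell$. Comparing (1.1) with Lemma 2.2 once more,
$$\sum_{u,i}\big(\ell(k,u)-c(k,u,i)\big)=k\sum_jh_{k,j}\,g(j/k)-w(k)=o(k^4).\tag{3.2}$$

### Step 2. From asymptotic equality to exact equality

We prove that $Q=\operatorname{gr}_\chi R$ is a domain, and that the following holds.

> **(E)** $\chi(s)\le\ell(k,\nu(s))$ for all $0\ne s\in R_k$. Every nonzero element of $S_{k,u}$ is the initial term of some $s$ for which equality holds.

The inequality is already known.

First, $\ell$ is integer-valued on $r\mathbb Z\times\mathbb Z^3$. Indeed, fix $\varepsilon>0$. By (3.2), all but $o(k^4)$ points of $\Gamma$ of degree $k$ satisfy $\ell-c<\varepsilon$. Any given lattice vector is therefore a difference of two such points, and $c$ is integer-valued.

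Call a nonzero element of $Q_{k,\lambda}$ **good** if it has a lift $s\in R_k$ with $\ell(k,\nu(s))=\lambda$. Define its initial term to be $\operatorname{in}(s)$. This is well defined, since two such lifts with different initial terms would have a difference with $\chi\le\lambda$. By the inequality in (E), a product of good elements is nonzero and good, and initial terms multiply.

Choose a basis of $R_k$ adapted to both $\chi$ and $\nu$. Let $Q'_k\subset Q_k$ be spanned by the classes of the basis vectors with $\chi=\ell(k,\nu)$. This subspace is graded by $\lambda$, and its nonzero homogeneous elements are good. By (3.2) and integrality,
$$\dim Q_k/Q'_k=o(k^4).\tag{3.3}$$

The ring $\mathcal R=\bigoplus_k H^0(\mathcal X,k\mathcal L)$ is a finitely generated normal domain, and $Q=\mathcal R/t\mathcal R$. So all associated primes of $Q$ have dimension $5$. Hence every nonzero bihomogeneous ideal of $Q$ has Hilbert polynomial of degree $4$, and by (3.3) it contains a good element. The product of two such ideals is then nonzero. So $Q$ is a domain.

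Fix a degree $k_0$. By (3.3) there is a good element $\beta$ of large degree with $\beta Q_{k_0}\subset Q'$. For $0\ne s\in Q_{k_0,\lambda}$ put
$$\tau=\operatorname{in}(\beta s)/\operatorname{in}(\beta).$$
It has a multidegree $(k_0,u)$ with $u\in\mathbb Z^3$ and $\ell(k_0,u)=\lambda$. It is a rational section of $(k_0-u_0)A+k_0N$.

We claim that $\tau\in S$. Fix $l\ge1$. For large $k$, (3.3) in degrees $k$ and $k+lkk_0$ provides a good $s'\in Q_k$ such that $s^{lk}s'$ is good. The identity $(\beta s)^{lk}s'=\beta^{lk}(s^{lk}s')$ gives
$$\tau^{lk}\operatorname{in}(s')=\operatorname{in}(s^{lk}s')\in S.$$
The section $\operatorname{in}(s')$ vanishes to order at most $2k$ at each point of $C$. So $\tau$ has order at least $-2/l$ everywhere. Also $lu\in(lk_0+1)P-P$. Letting $l\to\infty$ shows that $\tau$ is regular and $u\in k_0P$. This proves the claim.

Lift $\beta Q_{k_0,\lambda}$ linearly to $R$ using the adapted basis. Passing to initial terms preserves dimension, so the claim gives
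$$\dim Q_{k_0,\lambda}\le\sum_{u:\ \ell(k_0,u)=\lambda}\dim S_{k_0,u}.$$
Both sides sum over $\lambda$ to $h(k_0)$, so equality holds for each $\lambda$. The left side of (3.2) therefore vanishes in degree $k_0$. This proves (E).

Since $Q$ is a domain, $\mathcal X_0$ is integral, and $v(s/s')=\chi(s)-\chi(s')$ is the valuation that it induces on $\mathbb C(X)$. We evaluate valuations on sections by trivialising at the centre. After shifting the linearisation, we may assume that $\chi=v$.

### Step 3. The induced valuation on $D$

We use the following observation twice.

> **(M)** Let $v'$ be a valuation on $K(x_1,\dots,x_l)$, trivial on $K$, with $v'(x_i)=\zeta_i$. Suppose that for each nonzero polynomial $f$, the value $v'(f)$ is at most the $\zeta$-weight of some monomial of $f$. Then $v'$ is monomial.

Indeed, the value of a $\zeta$-homogeneous polynomial is then exactly its weight.

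Let $\chi_D$ be the filtration induced by $\chi$ on $\bigoplus R_{k,j}$, by maximising over lifts. It does not depend on the frame, and it satisfies (E).

Suppose $s\in R_{k,j}$ has $\chi_D(s)<\ell(k,\nu(s))$. Subtract an element with the same initial term for which equality holds. This raises $\nu(s)$ without changing the class of $s$ in $\operatorname{gr}_{\chi_D}$. After finitely many steps we reach equality. So every homogeneous class is good, and $\chi_D$ is additive on products. Hence there is a valuation $\bar v$ on $\mathbb C(D)$ such that $\chi_D-\bar v$ is constant on each $R_{k,j}\setminus0$.

**Now choose any frame such that $Z$ contains a point $o$ of the centre of $\bar v$**, and let $\ell$ refer to this frame.

For $j\ge1$, take $a\in S_{k,(k-j,0,0)}$ not vanishing at $o$. Every element of $R_{k,j}$ with initial term $a$ has $\bar v=0$. So (E) gives
$$\chi_D=\bar v+\ell_0k+\xi_0(k-j),\qquad 0\le\bar v\le\xi_1\nu_1+\xi_2\nu_2\qquad\text{on }R_{k,j}\setminus 0.\tag{3.4}$$

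Apply this to monomials. We find that $\bar v$ is trivial on $K$, that $\bar v(f_1)=\bar v(y)=0$, and that
$$0\le\bar v(f_2)\le\xi_1,\qquad 0\le\bar v(z)\le\xi_2.$$
The only elements of $R_{k,j}$ with $(\nu_1,\nu_2)=(j,m)$ are those of the form $af_2^jz^m$. So (E) forces $\bar v(f_2)=\xi_1$ and $\bar v(z)=\xi_2$.

By (M), $\bar v$ is monomial in $f_2/f_1$ and $z/y$, with weights $\xi_1,\xi_2\ge0$. Its centre is the subvariety $C\times B'\times \Pi'$ in the statement of the theorem.

### Step 4. Admissibility, and the equality $v=v_\xi$

Fix $k$, and let $a\in H^0(C,A+kN)$. Since $kN$ has no cohomology, there are unique quartic forms $\gamma'_i(a)$ and $\gamma''_i(a)$, with coefficients in $\Gamma(C',kN)$ and $\Gamma(C'',kN)$, such that
$$\gamma_i'(a)-\gamma_i''(a)=ae_i.$$
By (2.1),
$$\psi_i(a)=af_i'+\gamma_i'(a)\sigma=af_i''+\gamma_i''(a)\sigma$$
is a global section of $\mathcal O(1)+kN$.

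With $m=m(k,1)$, put $s_i(a)=\sigma^{k-1}y^m\psi_i(a)\in R_k$. Since $R_{k,0}=0$, an element of $R_{k,1}$ has a unique lift to $R_k$. So for $a\ne0$, (3.4) gives
$$\chi(s_1(a))=\ell_0k+(k-1)\xi_0,\qquad\chi(s_2(a))=\ell_0k+(k-1)\xi_0+\xi_1.\tag{3.5}$$

Let $a,\hat a$ be a basis of $H^0(C,A+kN)$. These two sections have no common zero. Put
$$d_i=\hat a\gamma_i'(a)-a\gamma_i'(\hat a)=\hat a\gamma_i''(a)-a\gamma_i''(\hat a).$$
A coefficient of the quartic form $d_i$ vanishes if and only if the same coefficient of $e_i$ does. One direction is clear. For the other, suppose the coefficient of $d_i$ vanishes. Then the corresponding coefficients of $\gamma_i'(a)/a$ and $\gamma_i''(a)/a$ are regular on $C'$ and $C''$. Their difference, which is the coefficient of $e_i$, is then a coboundary, hence zero.

So $d_i$ and $e_i$ have the same order $n_i$ at $z=0$. Below, an index with $e_i=0$ is omitted.

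The section $s=s_1(a)s_2(\hat a)-s_1(\hat a)s_2(a)$ has leading term $y^{2m}(d_1f_2-d_2f_1)\in R_{2k,1}$. By (3.4) and (3.5),
$$2\ell_0k+(2k-2)\xi_0+\xi_1\ \le\ \chi(s)\ \le\ 2\ell_0k+(2k-1)\xi_0+\min(\xi_1+n_1\xi_2,\ n_2\xi_2).$$
That is,
$$\xi_0+n_1\xi_2\ge0,\qquad \xi_0+n_2\xi_2\ge\xi_1.\tag{3.6}$$
Since $e$ is free, some $n_i$ is zero. So $\xi_0\ge0$, and (3.6) says exactly that $\xi$ is admissible.

By (E), the least weight on $R_k$ is now $\ell_0k$. Since $\chi=v$ and $L_e$ is ample, $\ell_0=0$. Any nonzero $\phi\in\mathcal O_{X,Z}$ is a quotient $s/s'$ of sections with $s'|_Z\ne0$. Hence
$$0\le v(\phi)\le\xi\cdot\nu(\phi).\tag{3.7}$$
So the centre of $v$ contains $Z$, the valuation $v$ is trivial on $K$, and $v(y)=v(f_1')=v(\psi_1(a))=0$.

Now (3.5) gives $v(\sigma)=\xi_0$ and $v(\psi_2(a))=\xi_1$. The same argument for $\sigma^{k-1}z^m\psi_1(a)$ gives $v(z)=\xi_2$.

The form $\gamma_2'(a)$ is divisible by $z^{n_2}$, and is zero if $e_2=0$. So (3.6) gives $v(\gamma_2'(a)\sigma)\ge\xi_1$, and hence $v(f_2')\ge\xi_1$. Equality holds by (3.7). Thus $v(z_i)=\xi_i$ for $i=0,1,2$. By (3.7) and (M), $v=v_\xi$.

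### Step 5. Conclusion

Both $\mathcal X_0$ and $(\mathcal X_\xi)_0$ are integral. Their valuations on $\mathbb C(X)(t)$ are $\mathbb C^*$-invariant, take the value $1$ on $t$, and restrict to $v$. So these valuations coincide.

Hence $\mathcal X\dashrightarrow\mathcal X_\xi$ is an isomorphism in codimension one. It identifies $\mathcal L$ with $\mathcal L_\xi$, after adding a multiple of the central fibre. Both are relatively nef, so by the negativity lemma their pullbacks to a common resolution agree.

Thus $\mathcal L_\xi$ is relatively semiample. By Lemma 2.1, $e(0)$ is free and $\mathcal L_\xi$ is relatively ample. Therefore $\mathcal X\cong\mathcal X_\xi$. ∎

## 4. Proofs of Theorems B and C

**Lemma 4.1.** *If $e_1,e_2$ are linearly independent, then $\operatorname{Aut}^0(X_e)$ embeds in the stabiliser of their span in $\operatorname{Aut}(B)$.*

*Proof.* By Blanchard's lemma, an element of $\operatorname{Aut}^0(X_e)$ covers a pair $(\tau,\gamma)$, where $\tau$ is a translation of $C$ and $\gamma\in\operatorname{Aut}B$. It comes from an isomorphism $(\tau,\gamma)^*\mathcal E_e\cong\mathcal E_e\otimes N'$ with $N'\in\operatorname{Pic}^0(C)$.

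By degrees along $B$, this isomorphism respects the line subbundles. So $N'$ is trivial and $\tau^*A\cong A$. Only finitely many translations fix $A$, so $\tau$ is the identity by connectedness. Comparing extension classes, $\gamma$ preserves the span of $e_1,e_2$.

Suppose $\gamma=1$, and scale the automorphism of $\mathcal E_e$ to be the identity on $\mathcal O(4H)$. It is then the identity on $A^{\oplus2}$, because $e_1,e_2$ are independent. Since $\operatorname{Hom}(A,\mathcal O(4H))=0$, it is the identity. ∎

### Proof of Theorem B

Let $\epsilon_1,\epsilon_2$ be a basis of $H^1(C,-A)$, and take
$$e=(\epsilon_1y^4,\ \epsilon_2z^4).$$
This is free, so $(X,L)=(X_e,L_e)$ is K-semistable by Theorem 2.3. By (2.1), $T=\mathbb C^*$ acts on $(X,5L)$ by $(z,f_2)\mapsto(\tau z,\tau^4f_2)$. By Lemma 4.1, $\operatorname{Aut}^0(X)=T$.

Consider a $\mu_3$-equivariant test configuration with $\mathrm{DF}=0$. The group $\mu_3$ fixes only the coordinate points of $B$ and of $\Pi$. So in Theorem 2.3 we may use the given frame, up to swapping $y,z$ and swapping $f_1,f_2$.

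In such a frame each $e_i(t)$ is a power of $t$ times $e_i$. Each $e_i$ vanishes at some point of $B$. So $e(0)$ is free only if both powers are $t^0$. Then $e(t)=e$, and the test configuration is a product. This proves (1) for $\mu_3$, and hence for $T$.

Solving for $\xi$ shows that these products have $\xi$ proportional to $(0,4,1)$. Their measures $\mathrm{DH}$ are symmetric about their means. Indeed, the involution $u\mapsto(u_0,\,j-u_1,\,m-u_2)$ preserves $\dim S_{k,u}$ and sends $4u_1+u_2$ to $21k/5-(4u_1+u_2)$. Since $\operatorname{Aut}^0(X)=T$, every product test configuration is among these.

Now use the frame with coordinates $(f_1,f_1+f_2)$ on $\Pi$, and take $\xi=(1,1,0)$. Then
$$e(t)=(t\,\epsilon_1y^4,\ \ \epsilon_1y^4+\epsilon_2z^4).$$
The second entry vanishes nowhere on $B$, because $\epsilon_1,\epsilon_2$ are independent. So $\mathcal X=\mathcal X_\xi$ is a test configuration with smooth central fibre and $\mathrm{DF}=0$.

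Its measure $\mathrm{DH}$ has support $[0,1]$ and mean
$$\tfrac12\int_0^1p(x)\,(1-x/2)\,dx=\tfrac{11}{16}.$$
This measure is not symmetric, so $\mathcal X$ is not a product. This proves (2).

A $T$-equivariant test configuration with $M\le0$ becomes a product after base change, by (1). So its measure $\mathrm{DH}$ is symmetric. This proves (3). ∎

### Proof of Theorem C

Take $0\ne\epsilon\in H^1(C,-A)$ and
$$e=\big(\epsilon\,(y^4+z^4),\ \epsilon\,y^2z^2\big).$$
The pencil $\langle y^4+z^4,\,y^2z^2\rangle$ has no base point, contains no fourth power, and has six ramification points. So $e$ is free, and $\operatorname{Aut}^0(X_e)$ is trivial by Lemma 4.1.

Take any frame and an admissible $\xi$ with $e(0)$ free. Both entries of $e(0)$ are nonzero, since a single quartic form has a zero.

If $\xi_2>0$, both entries are $\epsilon$ times a monomial. Freeness forces the monomials to be $y^4$ and $z^4$. Then $z^4$ lies in the pencil, which is impossible. So $\xi_2=0$, and the non-vanishing of both entries gives $\xi=0$. By Theorem 2.3, $(X_e,L_e)$ is K-stable.

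For rational $0<c<1$, the class $L_e-cD\equiv(1-c)L_e+\frac{21}5cH$ is ample. So the deformation to the normal cone of $D$ with parameter $c$ is a test configuration [RT]. Up to a shift, its filtration is $\min(\operatorname{ord}_D,ck)$. Lemma 2.2 with $g(x)=\min(1-x,c)$ gives, as $c\to1$,
$$\mathrm{DF}=\Omega(1-c)\to0,\qquad J=c-\tfrac12\int pg\to\tfrac58 .$$
Hence $(X_e,L_e)$ is not uniformly K-stable.

A cscK polarised manifold with discrete automorphism group is uniformly K-stable [BDL, BHJ2]. So $c_1(L_e)$ contains no cscK metric. ∎

## 5. Proof of Theorem A

The plan is to make the filtration invariant in one large degree without increasing certain adjoint volumes. We then recover the Mabuchi functional by differentiating those volumes.

### 5.1. Facts about volumes

Let $\mathcal D$ be a big $\mathbb Q$-divisor on a smooth projective variety $\mathcal Y$ of dimension $n+1$. For divisible $k$, let $\mathcal Y_k\to\mathcal Y$ be a log resolution of $|k\mathcal D|$, with moving part $k\mathcal B_k$. We use three results.

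* **(V1)** [BFJ, Theorem A and §§2–3]. The volume is $C^1$ on the big cone, with differential $(n+1)\langle\mathcal D^n\rangle$. One has $\mathcal B_k^{n+1}\to\operatorname{vol}\mathcal D$, and $\mathcal B_k^n\cdot\gamma\to\langle\mathcal D^n\rangle\cdot\gamma$ for every divisor $\gamma$ on $\mathcal Y$. If $\mathcal D$ is nef, then $\langle\mathcal D^n\rangle=\mathcal D^n$.
* **(V2)** [BFJ, Corollary 3.4]. Suppose $\mathcal B$ and $\omega\pm\gamma$ are nef, $\omega$ is big, and $\omega-\mathcal B$ is pseudoeffective. Then for $0\le\varepsilon\le1$,
$$\operatorname{vol}(\mathcal B+\varepsilon\gamma)\ge\mathcal B^{n+1}+(n+1)\varepsilon\,\mathcal B^n\cdot\gamma-c_1\varepsilon^2,$$
where $c_1$ depends only on $n$ and $\omega^{n+1}$.
* **(V3)** [Tr, Theorem B and its proof]. The approximation by moving parts is *special*, that is, $K_{\mathcal Y_k/\mathcal Y}\cdot\mathcal B_k^n\to0$.

We also need a form of the lower semicontinuity of plurigenera. The proof is Siu's induction, in Păun's arrangement [Pa].

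**Lemma 5.1.** *Let $f:\mathcal W\to\mathbb A^1$ be a surjective projective morphism with connected fibres, with $\mathcal W$ a smooth variety. Let $\mathcal Y$ be a smooth component of $f^{-1}(0)$, and $\mathcal M$ an $f$-nef $\mathbb Q$-divisor. Then for very general $\tau$,*
$$\operatorname{vol}(K_{\mathcal Y}+\mathcal M|_{\mathcal Y})\le\operatorname{vol}(K_{\mathcal W_\tau}+\mathcal M|_{\mathcal W_\tau}).$$

*Proof.* We may assume that the left side is positive. Fix a divisible $q$ and put
$$D_l=l(K_{\mathcal W}+\mathcal Y)+q\lfloor l/q\rfloor\mathcal M+\mathcal H.$$
Here $\mathcal H$ is so ample that $D_i|_{\mathcal Y}$ is very ample for $0\le i<q$, and all sections of $D_0|_{\mathcal Y}$ extend to $\mathcal W$.

Let $0\ne s\in U:=H^0(\mathcal Y,q(K_{\mathcal Y}+\mathcal M))$. For $l=kq+i$ with $0\le i<q$, put $V_l=s^kH^0(\mathcal Y,D_i)$. We show by induction that the elements of $V_l$ extend to sections of $D_l$.

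Lift $V_l$ to a linear system on $\mathcal W$. Resolve it on a model $\mathcal W'$ on which the strict transform $\mathcal Y'$ is smooth. Its moving part $\mathcal B$ restricts on $\mathcal Y'$ to the pullback of $D_i$. Its fixed part restricts to the pullback of $k\operatorname{div}s$. So $\mathcal B$ is nef and big over $\mathbb A^1$.

Write $D_{l+1}=K_{\mathcal W}+\mathcal Y+D_l+\mathcal M'$, with $\mathcal M'\in\{0,q\mathcal M\}$. Kawamata–Viehweg vanishing gives $H^1(\mathcal W',K_{\mathcal W'}+\mathcal B+\mathcal M')=0$. So every section of $K_{\mathcal Y'}+D_i+\mathcal M'$ extends to a section of $K_{\mathcal W'}+\mathcal Y'+\mathcal B+\mathcal M'$.

Multiply by the equation of the fixed part and push forward. This shows that $s^kH^0(\mathcal Y,K_{\mathcal Y}+D_i+\mathcal M')$ extends to $D_{l+1}$. That space contains $V_{l+1}$, which completes the induction.

The powers $s^k$ span the image $U^k$ of $\operatorname{Sym}^kU$. Restriction to $\mathcal Y$ factors through the fibre at $0$ of the vector bundle $f_*\mathcal O(D_{kq})$. Hence
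$$\dim U^k\le h^0\big(\mathcal W_\tau,\,kq(K_{\mathcal W_\tau}+\mathcal M)+\mathcal H\big).$$
Let $k\to\infty$ and then $q\to\infty$, using Fujita approximation in the form [LM, Theorem D]. ∎

### 5.2. A convex function of filtrations

Fix a $G$-equivariant resolution $Y\to X$. A *model* is a smooth projective $\mathbb C^*$-equivariant modification $\mathcal Y$ of $Y\times\mathbb P^1$ over $t=0$, with simple normal crossing central fibre. Put
$$\mathcal K=K_{\mathcal Y/\mathbb P^1}+\mathcal Y_{0,\rm red}-\mathcal Y_0=K_Y+\mathcal A .$$
The divisor $\mathcal A$ records the log discrepancies of $(Y\times\mathbb P^1,Y\times0)$. So it is effective, is supported in $\mathcal Y_0$, and does not contain the strict transform of $Y\times 0$.

Let $mL$ be very ample. Let $\chi$ be a filtration of $R_m$ with adapted basis $s_i$ and weights $\lambda_i\in\mathbb Z_{\ge0}$. On a suitable model, the sections $s_i$ and $t^{-\lambda_i}s_i$ generate a line bundle $m\mathcal P_\chi$. The difference $\mathcal P_\chi-L$ is effective and supported in $\mathcal Y_0$.

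For rational $\varepsilon>0$ define
$$\Psi_\varepsilon(\chi)=\operatorname{vol}(\mathcal P_\chi+\varepsilon\mathcal K).$$
This is independent of the model and invariant under $G$. Put $\upsilon_\varepsilon=(n+1)\operatorname{vol}(L+\varepsilon K_Y)$.

**Lemma 5.2.**

1. *$\Psi_\varepsilon$ is non-decreasing in $\chi$. For positive integers $d$, we have $\Psi_\varepsilon(\chi+d)=\Psi_\varepsilon(\chi)+d\upsilon_\varepsilon/m$ and $\Psi_\varepsilon(d\chi)=d\,\Psi_\varepsilon(\chi)$.*
2. *For a fixed basis, $\Psi_\varepsilon$ is a subadditive function of the weights.*
3. *If $\bar\chi$ is the limit of $\chi$ under a one-parameter subgroup of $G$, then $\Psi_\varepsilon(\bar\chi)\le\Psi_\varepsilon(\chi)$.*

*Proof.* Consider a divisor $\mathcal D=L+\varepsilon K_Y+(\text{effective vertical})$ on a modification of $Y\times\mathbb P^1$ over finitely many points of $\mathbb P^1$. The direct image of $k\mathcal D$ on $\mathbb P^1$ contains the trivial bundle with fibre $H^0(Y,k(L+\varepsilon K_Y))$, with finite colength. Moreover $h^0(k\mathcal D)$ equals this colength plus $O(k^n)$. So $\operatorname{vol}\mathcal D$ is a sum of local contributions of the fibres, and adding $c\ge0$ fibres adds $c\,\upsilon_\varepsilon$.

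(1) Monotonicity is clear, and the first formula follows from the previous paragraph. Under the base change $t\mapsto t^d$, the divisor $\mathcal P_\chi$ pulls back to $\mathcal P_{d\chi}$. The new $\mathcal K$ is the pullback of the old one plus an effective exceptional divisor. This gives the second formula.

(2) Define $\Psi'_\varepsilon$ using $K_{\mathcal Y/\mathbb P^1}$ in place of $\mathcal K$. It can be computed on any smooth birational model that resolves the sections. Since $0\le K_{\mathcal Y/\mathbb P^1}-\mathcal K\le\mathcal Y_0$,
$$\Psi_\varepsilon\le\Psi_\varepsilon'\le\Psi_\varepsilon+\varepsilon\upsilon_\varepsilon .$$
So $\Psi_\varepsilon(\chi)=\lim_d\Psi'_\varepsilon(d\chi)/d$. It therefore suffices to prove (2) and (3) for $\Psi'_\varepsilon$.

Let $\lambda,\mu$ be weight vectors. On $Y\times\mathbb P^1\times\mathbb A^1_\tau$, resolve the system spanned by the $s_i$ and the $t^{-\lambda_i}(t-\tau)^{-\mu_i}s_i$, so that the strict transform of $\{\tau=0\}$ is smooth. Let $m\mathcal P$ be the moving part.

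Apply Lemma 5.1 to that strict transform, with $\mathcal M=\varepsilon^{-1}\mathcal P-K_{\mathbb P^1}$, and multiply by $\varepsilon^{n+1}$. The left side is $\Psi_\varepsilon'(\lambda+\mu)$. The right side is the sum of the local contributions at $t=0$ and $t=\tau$, namely $\Psi'_\varepsilon(\lambda)+\Psi'_\varepsilon(\mu)$.

(3) The orbit of $\chi$ extends to a family of flags over $\mathbb A^1_\tau$. Choose an adapted basis $s_i(\tau)$ for this family. Argue as in (2) with the sections $s_i(\tau)$ and $t^{-\lambda_i}s_i(\tau)$. ∎

### 5.3. An invariant filtration in degree $m$

Let $\chi_m$ be the filtration of $R_m$ given by $\mathcal X$, for divisible $m$. Shift the linearisation so that $m\le\chi_m\le c_0m$ for a constant $c_0$. Then $\mathcal P_{\chi_m}$ is the pullback of $\mathcal L$, which is nef and big. Put
$$V=\mathcal L^{n+1},\qquad\kappa=\mathcal K\cdot\mathcal L^n.$$

We construct a $G$-invariant integral filtration $\chi'_m$ of $R_m$, with $m\le\chi_m'\le c_0m$, such that
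$$\Psi_\varepsilon(\chi'_m)\le\Psi_\varepsilon(\chi_m)=\operatorname{vol}(\mathcal L+\varepsilon\mathcal K)\quad\text{for all rational }\varepsilon>0.\tag{5.1}$$

If $G$ is a torus, take the limit of $\chi_m$ under a generic one-parameter subgroup, as in [CS]. It has the same weights as $\chi_m$, and Lemma 5.2(3) gives (5.1).

For general $G$ we use Kempf's uniqueness argument [Ke]. The real filtrations of $R_m$, with the $\ell^2$ metric, form a complete CAT(0) space. Its geodesics are linear in a common adapted basis [BE, §3]. By Lemma 5.2(1) and (2), each $\Psi_\varepsilon$ extends to a Lipschitz convex function on the nonnegative real filtrations.

Consider the filtrations $\chi$ that satisfy $m\le\chi\le c_0m$, have the same mean weight as $\chi_m$, and satisfy $\Psi_\varepsilon(\chi)\le\Psi_\varepsilon(\chi_m)$ for all $\varepsilon$. They form a nonempty, closed, convex, $G$-invariant set. Its unique point nearest to the zero filtration is $G$-invariant. Round its weights down to obtain $\chi'_m$.

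Let $\pi_m$ be the distribution of the weights of $\chi'_m/m$. By construction,
$$\operatorname{mean}(\pi_m)\to E(\mathcal X),\qquad\limsup\operatorname{Var}(\pi_m)\le\|\mathcal X\|_2^2.\tag{5.2}$$
For a torus, $\pi_m\to\mathrm{DH}(\mathcal X)$.

Put $\mathcal P_m=\mathcal P_{\chi'_m}$. Let $\mathcal B\ge\mathcal P_m$ be a semiample $\mathbb Q$-divisor on a model, with $\mathcal B-L$ supported in the central fibre. Its relative ample model is a test configuration for $(X,L)$. We claim that, uniformly in $\lambda$ and $\mathcal B$,
$$\mathrm{DH}(\mathcal B)[\lambda,\infty)\ge\pi_m[\lambda,\infty)-O(1/m).\tag{5.3}$$

To prove this, fix an Okounkov valuation $\nu$ on $X$, with Okounkov body $\Delta_L$. Let $W=\{\chi'_m\ge\lambda m\}\subset R_m$, and let $\Sigma\subset m\Delta_L$ be the convex hull of $\nu(W\setminus0)$. Monotonicity of mixed volumes gives, uniformly,
$$\dim W\le\operatorname{vol}(\Sigma+[0,1]^n)\le\operatorname{vol}\Sigma+O(m^{n-1}).$$
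The concave transform of $\mathcal B$ pushes normalised Lebesgue measure on $\Delta_L$ forward to $\mathrm{DH}(\mathcal B)$ [BC, WN]. It is at least $\lambda$ on $\Sigma/m$. This proves (5.3).

Take $\mathcal B=\mathcal P_m$ and integrate (5.3) over $[0,c_0]$. By (5.2),
$$\liminf_m\mathcal P_m^{n+1}\ge V.\tag{5.4}$$

### 5.4. Controlling the canonical term

Realise $\mathcal P_m$ on a $G$-equivariant model $\mathcal Y$. Put
$$\mathcal D_\varepsilon=\mathcal P_m+\varepsilon\mathcal A,\qquad f(\varepsilon)=\operatorname{vol}\mathcal D_\varepsilon,\qquad\phi(\varepsilon)=\frac{f(\varepsilon)-V}\varepsilon .$$
Compare the log discrepancy models of Darvas–Zhang [DZ]. The divisor $\mathcal D_\varepsilon$ is big, and $f$ is $C^1$ and non-decreasing.

The normalised moving parts of $\mathcal D_\varepsilon$ satisfy
$$\mathcal P_m\le\mathcal B_k\le L+c_0\mathcal Y_0.\tag{5.5}$$
The first inequality holds because $\mathcal P_m$ is semiample and $\mathcal A\ge0$. The second holds because $\mathcal D_\varepsilon-L$ has coefficient at most $c_0$ along the strict transform of $Y\times0$.

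So (V2) applies to $\mathcal B_k$ and $\gamma=K_Y$, with one ample class $\omega$ on $Y\times\mathbb P^1$ that is independent of $m,\varepsilon,k$. Letting $k\to\infty$ gives
$$f(\varepsilon)+(n+1)\varepsilon\langle\mathcal D_\varepsilon^n\rangle\cdot K_Y-c_1\varepsilon^2\le\operatorname{vol}(\mathcal D_\varepsilon+\varepsilon K_Y)=\Psi_\varepsilon(\chi_m').$$
By (5.1) and (V1), the right side is at most $V+(n+1)\kappa\varepsilon+o(\varepsilon)$. Therefore
$$\phi(\varepsilon)+(n+1)\langle\mathcal D_\varepsilon^n\rangle\cdot K_Y\le(n+1)\kappa+o(1)\tag{5.6}$$
as $\varepsilon\to0$ through rational values, **uniformly in $m$**.

Since $|\langle\mathcal D_\varepsilon^n\rangle\cdot K_Y|\le\omega^{n+1}$, it follows that $\phi\le c_2$ for small $\varepsilon$, with $c_2>0$ independent of $m$.

By (V1), $(n+1)\langle\mathcal D_\varepsilon^n\rangle\cdot\mathcal A=f'=\phi+\varepsilon\phi'$. Combining this with (5.6) gives
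$$(n+1)\big(\langle\mathcal D_\varepsilon^n\rangle\cdot\mathcal K-\kappa\big)\le\varepsilon\phi'(\varepsilon)+o(1).\tag{5.7}$$

Fix $\delta>0$ and make the following choices in order.

* Choose a small rational $\varepsilon_0\le\delta$ such that the error term in (5.7) is less than $\delta$ on $(0,\varepsilon_0]$.
* Choose $\eta>0$ with $\delta\log(\varepsilon_0/\eta)>c_2+1$.
* By (5.4), choose $m\ge1/\delta$ with $f(0)\ge V-\eta$.

Then $\phi(\eta)\ge-1$ and $\phi(\varepsilon_0)\le c_2$. So the continuous function $\varepsilon\phi'(\varepsilon)$ cannot be at least $\delta$ on all of $(\eta,\varepsilon_0)$. By (5.7), some rational $\varepsilon$ in this interval satisfies
$$\langle\mathcal D_\varepsilon^n\rangle\cdot\mathcal K<\kappa+\delta,\qquad|f(\varepsilon)-V|\le(c_2+1)\delta .$$

For this $\varepsilon$, the base ideal of $|k\mathcal D_\varepsilon|$ is $G\times\mathbb C^*$-invariant and cosupported in $\mathcal Y_0$. So we can take $\mathcal Y_k$ to be a $G$-equivariant model. The relative ample model $\mathcal X'$ of $\mathcal B_k$ is then a $G$-equivariant test configuration for $(X,L)$.

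We have $\mathcal K_{\mathcal Y_k}\le\mathcal K_{\mathcal Y}+K_{\mathcal Y_k/\mathcal Y}$. By (V1) and (V3), for a suitable large $k$,
$$\mathcal K_{\mathcal Y_k}\cdot\mathcal B_k^n<\kappa+\delta,\qquad|\mathcal B_k^{n+1}-V|\le(c_2+2)\delta .$$
By (1.2) and the projection formula,
$$M(\mathcal X')\le M(\mathcal X)+O(\delta),\qquad E(\mathcal X')=E(\mathcal X)+O(\delta).$$

By (5.5), $\mathrm{DH}(\mathcal X')$ is supported in $[0,c_0]$. On this interval consider the function
$$\lambda\mapsto\mathrm{DH}(\mathcal X')[\lambda,\infty)-\pi_m[\lambda,\infty).$$
It is bounded below by $-O(1/m)$, by (5.3). Its integral is $E(\mathcal X')-\operatorname{mean}(\pi_m)$, which tends to $0$ with $\delta$. So it tends to $0$ in $L^1$. Together with (5.2) and the sentence following it, this gives the assertions about norms and about $\mathrm{DH}$ as $\delta\to0$.

Finally, suppose $\mathrm{DF}(\mathcal X)<0$. Then $M(\mathcal X')<0$ for small $\delta$. A suitable normalised base change of $\mathcal X'$ is $G$-equivariant and has $\mathrm{DF}<0$. ∎
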